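\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\reach}[1]{\stackrel{#1}{\rightsquigarrow}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\let\epsilon\varepsilon
\let\phi\varphi

\title{Small-time Global Exact Controllability of\\
Nonlinear Schr\"odinger Equations on Closed Manifolds}
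\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\begin{abstract}
We prove that a nonlinear Schr\"odinger equation on a closed Riemannian manifold can be steered exactly between two arbitrarily large states, in any positive time, by a force supported in an open set that meets every geodesic. This holds for all gauge-invariant real polynomial nonlinearities on surfaces, including in $H^1$, and for the cubic equation on three-manifolds in $H^s$, $s>1$, with either sign. On negatively curved surfaces any non-empty open set suffices. The main step lifts steady gas flows without vacuum to high-frequency waves, whose pressure acts outside the control region.
\end{abstract}

\section{Introduction}
Let $M$ be a smooth, closed, connected Riemannian manifold of dimension $d$, and let $\omega\subset M$ be open. We study the control system
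\begin{equation}\tag{NLS}
 i\partial_t\psi+\Delta\psi=F(\psi)+h,\qquad F(\psi)=P(|\psi|^2)\psi,\qquad \supp h(t)\subset\omega .
\end{equation}
Here $P$ is a real polynomial of degree $\sigma\ge1$ with leading coefficient $\mu\neq0$. The problem of small-time global exact controllability asks whether any two states can be joined by a solution in any prescribed time $T>0$.

Where $h=0$ and $\psi\ne0$, the Madelung substitution $\psi=\sqrt\rho\,e^{i\phi}$ turns (NLS) into the fluid equations
\begin{equation}\label{eq:fluid}
 \partial_t\rho+2\operatorname{div}(\rho\nabla\phi)=0,\qquad
 \partial_t\phi+|\nabla\phi|^2+P(\rho)=\frac{\Delta\sqrt\rho}{\sqrt\rho}.
\end{equation}
R.~Wegner \cite{We} showed for the Gross-Pitaevskii equation on the line that, once vacuum is excluded, one can pass between wave and fluid in both directions and so transfer well-posedness. Our construction of controls is loosely analogous, in that a fluid without vacuum is lifted to waves.

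On a curved manifold a single fast stream focuses at conjugate points. We therefore use a gas of streams moving in all directions, described by a density $\alpha$ on the unit sphere bundle. The gas is steady outside $\omega$ if $\alpha$ is constant along geodesics there. If $\alpha>0$, then $\sqrt\alpha$ is a smooth symbol, and its quantization applied to an incoherent wave takes the place of $\sqrt\rho\,e^{i\phi}$. As the second equation in \eqref{eq:fluid} suggests, the pressure of the gas shifts the phase of the state. The absence of vacuum also lets us perturb $\alpha$ with either sign.

\subsection{Related results for localized controls}
The set $\omega$ satisfies the \emph{geometric control condition} if every geodesic meets it. G.~Lebeau \cite{Le} showed that this type of condition gives controllability of the linear equation in any time. N.~Burq and M.~Zworski \cite{BZ} related linear controllability to resolvent estimates. S.~Dyatlov, L.~Jin and S.~Nonnenmacher \cite{DJN} proved it for every non-empty open subset of a surface with Anosov geodesic flow.

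The large-data theory starts with B.~Dehman, P.~G\'erard and G.~Lebeau \cite{DGL}. They proved exact controllability in $H^1$ for defocusing polynomial nonlinearities on closed surfaces, assuming geometric control and a unique continuation property. C.~Laurent treated intervals \cite{La1} and certain three-manifolds \cite{La2}, and C.~Loyola \cite{Lo} obtained unique continuation under geometric control. These works first damp the solution and then apply a local result, so their control time depends on the size of the data. For the defocusing cubic equation on tori with a strip condition, K.~Le Balc'h and J.~Martin \cite{LM} bound this time logarithmically in the energy. See \cite{La3} for a survey. To our knowledge it has been open whether, in the setting of \cite{DGL}, the time can be arbitrarily small, or even independent of the data.

\subsection{Related results in small time}
L.~Zhang and X.~Li \cite{ZL} obtain global exact controllability in any time on suitable Euclidean domains for globally Lipschitz nonlinearities, and also treat logarithmic ones. For power nonlinearities there are small-time results with controls that are not localized in space. A.~Sarychev \cite{Sa} forces finitely many Fourier modes. J.-M.~Coron, S.~Xiang and P.~Zhang \cite{CXZ} approximately control density and momentum in the semiclassical limit, using the hydrodynamic formulation. A.~Duca and V.~Nersesyan \cite{DN} control phases by potentials, and V.~Nersesyan \cite{Ne} proves global exact controllability by potentials on the circle. K.~Beauchard and E.~Pozzoli \cite{BP} pass from control of phases to approximate controllability of linear equations.

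Our proof borrows several further ideas. Excursions through large auxiliary solutions are Coron's return method \cite{Co}, and the successive enlargement of the set of controls follows A.~Agrachev and A.~Sarychev \cite{AS}. The smoothing effect of first-order damping under geometric control is due to L.~Aloui \cite{Al}. For $L^q$ bounds of random waves see \cite{BL}, for the creation of low frequencies by interacting waves see \cite{CDS}, and for fibre averages of first integrals of the geodesic flow see \cite{PU}.

\subsection{Functional analytic framework}
We assume throughout that
\begin{equation}\label{eq:range}
 (d=2,\ \sigma\ge1)\quad\text{or}\quad(d=3,\ \sigma=1),\qquad\text{and}\qquad s>\frac d2-\frac1{2\sigma}.
\end{equation}
These are all the energy-subcritical pairs $(d,\sigma)$ with $d\ge2$. Fix $p\in(2\sigma,\infty)$ with $s>\frac d2-\frac1p$. Solutions of (NLS) are understood in the Duhamel sense in
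\[
 \mathcal S_T=C([0,T];H^s(M))\cap L^p(0,T;L^\infty(M)),
\]
where they exist locally in time and are unique \cite{BGT}.

Our hypothesis on $\omega$ is that there is a real $\chi\in C_c^\infty(\omega)$ such that, for every $\epsilon>0$ and some $C_\epsilon\ge1$,
\begin{equation}\tag{H}
 \|u\|_{L^2}\le C_\epsilon\big(\lambda^{\epsilon-1}\|(\Delta+\lambda^2)u\|_{L^2}+\|\chi u\|_{L^2}\big)
 \qquad\text{for all }\lambda\ge C_\epsilon,\ u\in H^2(M).
\end{equation}

\begin{lemma}\label{lem:H}
Hypothesis (H) holds in each of the following cases:
\begin{enumerate}[(a)]
\item $\omega$ satisfies the geometric control condition.
\item $M$ is a surface with Anosov geodesic flow, for example one of negative curvature, and $\omega\ne\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (b), \cite[Theorem 2]{DJN} gives (H) for any $\chi\not\equiv0$, with $\lambda^{-1}\log\lambda$ in place of $\lambda^{\epsilon-1}$. Case (a) is classical. By compactness we can choose $\chi$ so that every geodesic meets $\{\chi\ne0\}$. If the estimate failed for $\epsilon=0$, there would be $\lambda_n\to\infty$ and normalized $u_n$ with $(\Delta+\lambda_n^2)u_n=o(\lambda_n)$ and $\chi u_n\to0$ in $L^2$. A semiclassical measure of this sequence is a flow-invariant probability measure on the sphere bundle \cite[Chapter 5]{Zw}. It vanishes over $\{\chi\ne0\}$, which is impossible.
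\end{proof}

We write $\zeta=(x,\xi)$ for points of the unit sphere bundle $SM$ and $\gamma_\zeta$ for the corresponding geodesic. The geodesic flow is $\Phi_t$ and its generator is $X$. Let $\langle a\rangle(x)=\int_{S_xM}a(x,\xi)\dd\xi$, where $\mathrm d\xi$ has total mass one. Define the real vector spaces
\begin{align*}
 \mathcal A&=\{a\in C^\infty(SM;\R): Xa\text{ is supported over a compact subset of }\omega\},\\
 \cV&=\{\langle a\rangle:a\in\mathcal A\}.
\end{align*}
The positive elements of $\mathcal A$ are the steady gas flows without vacuum. Fix an integer $k\ge\max\{s,2\}$.

\begin{definition}[Approximate reachability]
Let $u,u'\in C^\infty(M)$ and $\tau\ge0$. We write $u\reach{\tau}u'$ if, for every $\epsilon>0$, some solution of (NLS) with a piecewise smooth control starts at $u$ and, at a time not exceeding $\tau+\epsilon$, lies within $\epsilon$ of $u'$ in $H^k$.
\end{definition}
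This relation is closed under limits of $\tau$ and $H^k$-limits of $u'$. For a fixed control the solution depends continuously on its data in the algebra $H^k$. Hence
\begin{equation}\label{eq:trans}
 u\reach{\tau}u'\ \text{ and }\ u'\reach{\tau'}u''\qquad\Longrightarrow\qquad u\reach{\tau+\tau'}u''.
\end{equation}

\subsection{Main results}
The first theorem describes what can be done to a smooth state in negligible time.

\begin{theorem}[Approximate steering by a fast gas]\label{thm:core}
Assume \eqref{eq:range} and (H), and let $u\in C^\infty(M)$.
\begin{enumerate}[(i)]
\item $u\reach{0}e^{i\theta}u$ for every $\theta\in\cV$.
\item $u\reach{0}0$.
\end{enumerate}
\end{theorem}

From it we deduce the answer to the controllability problem.

\begin{theorem}[Small-time global exact controllability]\label{thm:main}
Assume \eqref{eq:range} and (H). For all $T>0$ and $\psi_0,\psi_1\in H^s(M)$ there is a control $h\in L^\infty(0,T;H^s(M))$, supported in $[0,T]\times\omega$, such that the solution of (NLS) with $\psi(0)=\psi_0$ exists in $\mathcal S_T$ and satisfies $\psi(T)=\psi_1$.

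In particular this holds under the geometric control condition, and for every non-empty open subset of a negatively curved surface.
\end{theorem}

\begin{remark}
On surfaces $s=1$ is allowed for every $P$. Theorem \ref{thm:main} thus gives the controllability statement of \cite{DGL} in arbitrary time, without a sign condition or a unique continuation hypothesis. In case (b) of Lemma \ref{lem:H} we know of no earlier large-data result for arbitrary $\omega$, even in large time.
\end{remark}

\begin{remark}
We make no assumption on conjugate points and do not need the geodesic X-ray transform to be injective. As in \cite{We}, we work with densities away from vacuum, while the estimates required here are proved below. The proof gives no useful bound on $h$. It does not cover $s=1$ in dimension three, energy-critical or supercritical powers, or manifolds with boundary.
\end{remark}

\textbf{Organization of the paper.}
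Theorem \ref{thm:core} is proved in \S2 and Theorem \ref{thm:main} in \S3. The appendices contain the proofs of three lemmas stated in \S2.

\section{Approximate steering by a fast gas}
We add high-frequency waves to the state and compute their averaged effect. The tools are collected in \S2.1. In \S2.2 a first wave produces the potentials in $\cV$. In \S2.3 the product of such a potential with a second wave produces a force anywhere on $M$.

\subsection{Notations and preliminaries}
Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with $-\Delta e_j=\lambda_j^2e_j$, and set $\Lambda=(1-\Delta)^{1/2}$. In mixed norms such as $L^2H^\nu$ the first exponent refers to time. Unless stated otherwise, time ranges over $[0,\tau]$ with $0<\tau\le1$.

\subsubsection{The damped equation}
We set
\[
 A=-i\Delta+\chi\Lambda\chi,\qquad \cL=i(\partial_t+A)=i\partial_t+\Delta+i\chi\Lambda\chi .
\]
The damping term is supported in $\omega$, so it can be made part of the control. The operator $\chi\Lambda\chi$ is non-negative and of order one, and $\Lambda^\nu A\Lambda^{-\nu}-A$ is bounded on $L^2$. Hence $e^{-tA}$ is a strongly continuous semigroup on every $H^\nu$.

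\begin{lemma}[Smoothing]\label{lem:smooth}
Let $\nu\in\R$ and $0<\epsilon<1$. For $u\in H^1(\R;H^{\nu+2})$ we have, with norms over $t\in\R$,
\begin{equation}\label{eq:planch}
 \|u\|_{L^2H^\nu}\lesssim\|(i\partial_t+\Delta)u\|_{L^2H^{\nu+\epsilon-1}}+\|\chi u\|_{L^2H^\nu}+\|u\|_{L^2H^{\nu-1}}.
\end{equation}
Moreover, if $0\le\delta<\delta'\le1$, then
\begin{equation}\label{eq:parab}
 \|e^{-tA}\|_{H^\nu\to H^{\nu+\delta}}\lesssim t^{-\delta'},\qquad 0<t\le1.
\end{equation}
\end{lemma}
The proof is in Appendix A.

Because of \eqref{eq:parab}, the damped equation is stable under weak convergence of its coefficients. Put $q=400\sigma$. We call $G$ an \emph{admissible nonlinearity} if
\[
 G(t,x,z)=\mu|z|^{2\sigma}z+\sum_{j+l\le2\sigma}c_{jl}(t,x)z^j\bar z^l,\qquad c_{jl}\in L^q((0,\tau)\times M).
\]
We solve $\cL r=G(r)$ in the Duhamel sense in the space
\[
 \cX=\begin{cases}
 C([0,\tau];H^{1-1/(4\sigma+2)}),& d=2,\\
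 C([0,\tau];H^{4/5})\cap L^8W^{4/5,16/7}\cap L^{12/5}L^{32},& d=3,
 \end{cases}
\]
where $W^{\nu,\ell}=\Lambda^{-\nu}L^\ell$.

\begin{lemma}[Averaging]\label{lem:avg}
Let $u\in C^\infty(M)$. All solutions below have initial value $u$.
\begin{enumerate}[(i)]
\item Let $G_N,G$ be admissible, and let the coefficients of $G_N$ converge weakly in $L^q$ to those of $G$. If $v\in\cX$ solves $\cL v=G(v)$, then for large $N$ there are solutions $r_N\in\cX$ of $\cL r_N=G_N(r_N)$, and $r_N\to v$ in $\cX$.
\item Let $r\in\cX$ solve $\cL r=G(r)$, where $G$ is admissible with smooth coefficients. Then $r$ is smooth. If in addition $G=F$ on $[t_0,\tau]$ for some $t_0<\tau$, then for every $\nu$ the norm $\|r(\tau)\|_{H^\nu}$ is bounded in terms of $\nu$, $\tau-t_0$ and $\|r\|_{\cX}$ only.
\end{enumerate}
\end{lemma}
The proof is in Appendix B. By interpolation, if solutions as in (ii) with a common $t_0$ converge in $\cX$, then their final values converge in $H^k$.

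\subsubsection{Incoherent waves}
Choose a real $\beta\in C_c^\infty((0,\infty))$ such that
\[
 K(y)=(2\pi)^{-d}\int_{\R^d}\beta(|\eta|)^2e^{iy\cdot\eta}\dd\eta
\]
satisfies $K(0)=1$. Let $g=(g_j)$ be independent standard complex Gaussians. For integers $N\ge1$ set
\[
 W_N(t,x)=N^{-d/2}\sum_j\beta(\lambda_j/N)\,g_j\,e^{-it\lambda_j^2}e_j(x).
\]
This finite sum solves $(i\partial_t+\Delta)W_N=0$. We have $\E[W_N(t,x)W_N(t,y)]=0$, and
\[
 K_N(x,y)=\E\big[W_N(t,x)\overline{W_N(t,y)}\big]
\]
is the kernel of $N^{-d}\beta(\sqrt{-\Delta}/N)^2$.

The operator $\beta(\sqrt{-\Delta}/N)$ is a semiclassical pseudodifferential operator with parameter $1/N$ and principal symbol $\beta(|\eta|)$, see \cite[Chapter 14]{Zw}. This has three standard consequences. The first two are
\begin{equation}\label{eq:kernel}
 |K_N(x,y)|\lesssim(1+N\dist(x,y))^{-2},\qquad K_N\big(x,\exp_x(y/N)\big)\to K(y)\quad(y\in T_xM).
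\end{equation}
The third is the local Weyl law. If $B$ is a classical pseudodifferential operator of order zero whose principal symbol equals $a$ on $S^*M\cong SM$, then
\begin{equation}\label{eq:weyl}
 \E|BW_N(t,x)|^2\to\langle|a|^2\rangle(x)\qquad\text{uniformly in }(t,x).
\end{equation}

We call a sequence of smooth random fields $Z_N(t)=T_N(t)g$ \emph{incoherent} if $T_N(t)$ is real-linear, involves finitely many $g_j$, and satisfies
\begin{equation}\label{eq:incoh}
 \sup_t\|T_N(t)\|_{\ell^2\to H^\nu}\lesssim N^{\nu-d/2},\qquad \nu\in\{0,d\}.
\end{equation}
For example, $BW_N$ is incoherent.

\begin{lemma}\label{lem:lln}
Let $Q_N$ be a fixed vector-valued polynomial evaluated at finitely many incoherent fields and their conjugates. For each large $N$ one can choose a value of $g$ so that $Q_N-\E Q_N\rightharpoonup0$ in $L^q((0,\tau)\times M)$.
\end{lemma}
\begin{proof}
By \eqref{eq:incoh} and $\|u\|_{L^\infty}^2\lesssim\|u\|_{L^2}\|u\|_{H^d}$, the functionals $g\mapsto Z_N(t,x)$ are uniformly bounded on $\ell^2$. All moments of $Z_N(t,x)$ are therefore bounded uniformly in $N,t,x$. In particular $\E Q_N$ is bounded, and for some $C$ we have $\|Q_N\|_{L^q}\le C$ with probability at least $\frac12$.

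Let $|\phi|\le1$. By \eqref{eq:incoh} with $\nu=0$, the gradient of $\iint Q_N\phi$ with respect to $g$ has norm $\lesssim N^{-d/2}\|Q_N'\|_{L^2L^2}$, where $Q_N'$ is the derivative of the polynomial evaluated at the same fields. The Gaussian Poincar\'e inequality gives $\operatorname{Var}\iint Q_N\phi\lesssim N^{-d}$.

Take functions $|\phi_l|\le1$ with dense span in $L^{q'}$. By Chebyshev's inequality,
\[
 \Big|\iint(Q_N-\E Q_N)\phi_l\Big|\le N^{-1/4}\qquad\text{for all }l\le N
\]
outside an event of probability $O(N^{3/2-d})=o(1)$. We choose $g$ for which both this and the $L^q$ bound hold.
\end{proof}

For a standard complex Gaussian $g_0$ we have $\E[g_0^j\bar g_0^l]=j!\,\delta_{jl}$. A gas of density $\rho\ge0$ therefore changes $F$ into
\begin{equation}\label{eq:Frho}
 F_\rho(z)=\E F(z+\sqrt\rho\,g_0)=\sum_{j=0}^\sigma\rho^jF^{[j]}(z),\qquad
 F^{[0]}=F,\quad F^{[\sigma]}(z)=\mu(\sigma+1)!\,z,
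\end{equation}
where the $F^{[j]}$ are polynomials in $z,\bar z$ of degree at most $2(\sigma-j)+1$.

\subsection{Proof of Theorem \ref{thm:core} (i)}
The following lemma lifts a gas without vacuum to controlled solutions.

\begin{lemma}\label{lem:lift}
Let $\alpha\in\mathcal A$ be positive, $\rho=\langle\alpha\rangle$ and $b\in C_c^\infty((0,\tau);\R)$. If $v$ is a smooth solution of
\begin{equation}\label{eq:gas}
 \cL v=F_{b(t)^2\rho(x)}(v)\qquad\text{on }[0,\tau]\times M,
\end{equation}
then $v(0)\reach{\tau}v(\tau)$.
\end{lemma}
\begin{proof}
Since $\alpha>0$, we have $\sqrt\alpha\in\mathcal A$. Let $B$ be a classical operator of order zero with this principal symbol. Choose $\chi_1\in C_c^\infty(\omega)$ equal to one on the projection of $\supp X\sqrt\alpha$. The principal symbol of the first-order operator $[\Delta,B]$ is a multiple of $X\sqrt\alpha$, so $(1-\chi_1)[\Delta,B]$ has order zero. The wave $w_N=bBW_N$ solves
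\[
 (i\partial_t+\Delta)w_N=b\chi_1[\Delta,B]W_N+E_N,\qquad
 E_N=ib'BW_N+b(1-\chi_1)[\Delta,B]W_N .
\]
Both $w_N$ and $E_N$ are incoherent.

Consider the admissible nonlinearity $G_N(z)=F(z+w_N)-E_N$. The variable $w_N(t,x)$ is a circular Gaussian, and its variance tends uniformly to $b^2\rho$ by \eqref{eq:weyl}. Also $\E E_N=0$. By Lemma \ref{lem:lln} we can choose $g$ so that the coefficients of $G_N$ converge weakly in $L^q$ to those of $F_{b^2\rho}$. Near $t=\tau$ we have $G_N=F$. Lemma \ref{lem:avg} gives smooth solutions of $\cL r_N=G_N(r_N)$ with $r_N(0)=v(0)$ and $r_N(\tau)\to v(\tau)$ in $H^k$.

The sum $\psi_N=r_N+w_N$ solves (NLS) with the smooth control
\[
 h_N=b\chi_1[\Delta,B]W_N-i\chi\Lambda\chi r_N,
\]
which is supported in $\omega$. It agrees with $r_N$ at $t=0$ and $t=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core} (i)]
Let $\alpha,\rho$ be as above and $\kappa>0$. Choose a real $b_0\in C_c^\infty((0,1))$ with $(\sigma+1)!\int b_0^{2\sigma}=\kappa$, and put $b(t)=\tau^{-1/(2\sigma)}b_0(t/\tau)$. Then $\int_0^\tau b^{2j}\dd t=O(\tau^{1/\sigma})$ for $j<\sigma$. By \eqref{eq:Frho}, the function
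\[
 \tilde v(t)=\exp\Big(-i\mu(\sigma+1)!\,\rho^\sigma\int_0^tb^{2\sigma}\Big)u
\]
solves \eqref{eq:gas} up to an error $O(\tau^{1/\sigma})$ in $L^1H^k$. On bounded subsets of $H^k$ the nonlinearity has Lipschitz constant $O(1+b(t)^{2\sigma})$, whose time integral is bounded independently of $\tau$. By Gr\"onwall's inequality, for small $\tau$ the solution $v$ of \eqref{eq:gas} with $v(0)=u$ exists on $[0,\tau]$ and satisfies $\|v-\tilde v\|_{L^\infty H^k}=O(\tau^{1/\sigma})$. It is smooth by Lemma \ref{lem:avg} (ii). Applying Lemma \ref{lem:lift} and letting $\tau\to0$, we obtain
\[
 u\reach{0}e^{-i\mu\kappa\rho^\sigma}u .
\]

Now let $\theta=\langle a\rangle$ with $a\in\mathcal A$. For an integer $n$ take $\kappa=2\pi n/|\mu|$ and $\alpha=1-a/(\mu\kappa\sigma)$. For large $n$ this gas has no vacuum, and
\[
 -\mu\kappa\rho^\sigma=-\mu\kappa+\theta+O(1/n)\qquad\text{in }C^k(M).
\]
Since $\mu\kappa\in2\pi\mathbb Z$, the claim follows as $n\to\infty$.
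\end{proof}

\subsection{Proof of Theorem \ref{thm:core} (ii)}
We first pass from phases to time-dependent potentials.

\begin{lemma}\label{lem:split}
Let $V,h,\psi$ be smooth on $[0,\tau]\times M$, with $V(t)\in\cV$ for all $t$ and $h$ supported in $[0,\tau]\times\omega$. If
\[
 i\partial_t\psi+\Delta\psi=F(\psi)+V\psi+h,
\]
then $\psi(0)\reach{\tau}\psi(\tau)$.
\end{lemma}
\begin{proof}
Let $\delta=\tau/n$ and $t_j=j\delta$. Let $U_j$ be the flow of (NLS) with control $h$ from $t_j$ to $t_{j+1}$, followed by multiplication with $e^{-i\delta V(t_j)}$. On a fixed ball of $H^k$ and for small $\delta$, this map is well defined, preserves smoothness and has Lipschitz constant $1+O(\delta)$. As $\psi$ is smooth, Taylor expansion in time gives $U_j\psi(t_j)=\psi(t_{j+1})+O(\delta^2)$ in $H^k$. By induction on $j$,
\[
 U_{n-1}\cdots U_0\psi(0)=\psi(\tau)+O(\delta)\qquad\text{in }H^k.
\]
Part (i) and \eqref{eq:trans} show that $\psi(0)\reach{\tau}U_{n-1}\cdots U_0\psi(0)$. Let $n\to\infty$.
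\end{proof}

We obtain oscillating elements of $\cV$ by integrating along geodesics. For $m\in C_c^\infty(\R\times SM)$ set
\[
 R_mu(\zeta)=\int_\R m(t,\zeta)\,u(\gamma_\zeta(t))\dd t,\qquad \cN_mu=\langle R_mu\rangle .
\]

\begin{lemma}\label{lem:xray}
The operator $\cN_m:H^\nu(M)\to H^{\nu+1}(M)$ is bounded for every $\nu\in\R$.
\end{lemma}
This is a known mapping property of X-ray transforms. Appendix C contains a proof that allows conjugate points.

Fix an even $\vartheta\in C^\infty(\R)$ which is positive on $(-1,1)$ and zero elsewhere. For $L>0$ define
\[
 m_L=m_L^+m_L^-,\qquad
 m_L^\pm(t,\zeta)=\int_{\pm t'>0}\chi(\gamma_\zeta(t'))^2\,\vartheta\Big(\frac{t'-t}L\Big)\dd t'.
\]
The weight $m_L$ is smooth, non-negative and supported in $|t|\le L$.

\begin{lemma}\label{lem:corr}
The operator $\cN_{m_L}$ maps $C^\infty(M;\R)$ into $\cV$. There are bounded measurable functions $c_L\ge0$ on $M$ with the following properties.
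\begin{enumerate}[(i)]
\item For $f\in C^\infty(M)$, pointwise and boundedly as $N\to\infty$,
\[
 N\,\E\big[W_N\,\cN_{m_L}(f\overline{W_N})\big]\to c_Lf .
\]
\item There are $L_n>0$ and $\phi_n\in C^\infty(M)$ with $c_{L_n}\phi_n\to1$ in $L^q(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integration by parts in $t$ gives $XR_mu=R_{(X-\partial_t)m}u$. Since
\[
 (X-\partial_t)m_L^\pm(t,x,\xi)=\mp\chi(x)^2\,\vartheta(t/L),
\]
the function $XR_{m_L}u$ is supported over $\supp\chi$. This proves the first assertion.

(i) The expectation equals
\[
 \int_{S_xM}N\int_{-L}^Lm_L(t,\zeta)\,f(\gamma_\zeta(t))\,K_N(x,\gamma_\zeta(t))\dd t\dd\xi,\qquad\zeta=(x,\xi).
\]
Geodesics are minimizing on intervals shorter than the injectivity radius. So for each $\delta>0$ the set of $|t|\le L$ with $\dist(x,\gamma_\zeta(t))<\delta$ has measure at most $C(L)\delta$. By \eqref{eq:kernel}, $N$ times the inner integral is then bounded by $C(L)\|f\|_{L^\infty}$.

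Fix $\zeta$. The times $t_i$ with $\gamma_\zeta(t_i)=x$ are separated by at least the injectivity radius. Outside fixed small neighbourhoods of them the contribution is $O(1/N)$. Near $t_i$ we substitute $t=t_i+t'/N$ and use $\gamma_\zeta(t)=\exp_x(t'\dot\gamma_\zeta(t_i)/N)$. By \eqref{eq:kernel}, this part converges to $c_*m_L(t_i,\zeta)f(x)$, where
\[
 c_*=\int_\R K(t'\xi)\dd t'=(2\pi)^{1-d}\int_{\R^{d-1}}\beta(|\eta|)^2\dd\eta>0 .
\]
Dominated convergence in $\xi$ gives (i) with
\begin{equation}\label{eq:cL}
 c_L(x)=c_*\int_{S_xM}\ \sum_{t:\,\gamma_\zeta(t)=x}m_L(t,\zeta)\dd\xi\ \ge\ c_*\int_{S_xM}m_L(0,\zeta)\dd\xi .
\end{equation}

(ii) Let $O\subset SM$ be the open set lying over $\{\chi\ne0\}$. It is non-empty, as (H) applied to eigenfunctions shows. Apply Poincar\'e recurrence to $O$ and take the union of the exceptional sets over rational time shifts. It follows that almost every $\zeta$ whose orbit meets $O$ does so at both positive and negative times. For such $\zeta$ we have $m_L(0,\zeta)>0$ for all large $L$.

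For every $x$, the set of $\xi\in S_xM$ whose orbit meets $O$ is open and non-empty, because $M$ is connected. Fubini's theorem and \eqref{eq:cL} show that for almost every $x$ we have $c_L(x)>0$ for all large $L$. Hence $L$ and $\delta>0$ can be chosen so that the complement of $\{c_L\ge\delta\}$ has arbitrarily small measure. It remains to approximate $c_L^{-1}\mathbf 1_{\{c_L\ge\delta\}}$ in $L^q$ by smooth functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core} (ii)]
\textbf{A path to zero.}
Let $\tau$ be so small that $\cL v^0=F(v^0)$, $v^0(0)=u$ has a smooth solution on $[0,\tau]$. Multiply $v^0$ by a smooth function of $t$ which is one near $0$ and zero near $\tau$, and call the result $v$. Then $f^0=\cL v-F(v)$ lies in $C_c^\infty((0,\tau)\times M)$. Choose a real $b\in C_c^\infty((0,\tau))$ with $bf^0=f^0$. By \eqref{eq:Frho},
\[
 \cL v=F_{b^2}(v)+bf,\qquad f=f^0-\sum_{j=1}^\sigma b^{2j-1}F^{[j]}(v)\in C_c^\infty((0,\tau)\times M).
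\]
Take $L_n,\phi_n$ from Lemma \ref{lem:corr} (ii). By Lemma \ref{lem:avg} (i), for large $n$ there are solutions of
\begin{equation}\label{eq:vn}
 \cL v_n=F_{b^2}(v_n)+b\,c_{L_n}\phi_nf,\qquad v_n(0)=u,
\end{equation}
and $v_n\to v$ in $\cX$.

\textbf{Producing the force.}
Fix $n$ and define the real potential
\[
 V_N(t)=2N\,\cN_{m_{L_n}}\Real\big(\phi_nf(t)\overline{W_N(t)}\big)\in\cV .
\]
By Lemma \ref{lem:xray}, and since $W_N$ only contains frequencies comparable to $N$,
\[
 \|V_N(t)\|_{H^\nu}\lesssim N\|W_N(t)\|_{H^{\nu-1}}\lesssim N^{\nu-d/2}\|g\|_{\ell^2}.
\]
So $V_N$ is incoherent. Consider the admissible nonlinearity
\[
 G_N(z)=F(z+bW_N)+V_Nz+bV_NW_N-ib'W_N .
\]
We have $\E V_N=\E W_N=0$, and $\E|W_N|^2\to1$ uniformly. Since $\E[W_N(t,x)W_N(t,y)]=0$, Lemma \ref{lem:corr} (i) gives
\[
 \E[V_NW_N]=N\,\E\big[W_N\,\cN_{m_{L_n}}(\phi_nf\overline{W_N})\big]\to c_{L_n}\phi_nf\qquad\text{in }L^q((0,\tau)\times M).
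\]
By Lemma \ref{lem:lln} we can choose $g$ so that the coefficients of $G_N$ converge weakly in $L^q$ to those in \eqref{eq:vn}. Lemma \ref{lem:avg} yields smooth solutions of $\cL r_{n,N}=G_N(r_{n,N})$ with $r_{n,N}(0)=u$ and $r_{n,N}\to v_n$ in $\cX$ as $N\to\infty$.

The function $\psi=r_{n,N}+bW_N$ solves
\[
 i\partial_t\psi+\Delta\psi=F(\psi)+V_N\psi-i\chi\Lambda\chi r_{n,N},
\]
so Lemma \ref{lem:split} gives $u\reach{\tau}r_{n,N}(\tau)$.

\textbf{Conclusion.}
Choose $N(n)$ so that $r_{n,N(n)}\to v$ in $\cX$. All these functions solve $\cL r=F(r)$ on a common interval $[t_0,\tau]$, where $b$ and $f$ vanish. By Lemma \ref{lem:avg} (ii), $r_{n,N(n)}(\tau)\to v(\tau)=0$ in $H^k$. Hence $u\reach{\tau}0$ for every small $\tau>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
To apply Theorem \ref{thm:core} we must make the initial state smooth and remove a small final error. Replacing $\psi$ by $e^{iP(0)t}\psi$ only rotates the target and the control, so we assume $P(0)=0$.

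By \cite{BGT}, our choice of $p$ and $s$ gives $\|e^{it\Delta}u\|_{L^p(0,1;L^\infty)}\lesssim\|u\|_{H^s}$. Minkowski's inequality and the product estimate in $H^s\cap L^\infty$ then yield, for $\tau\le1$,
\begin{equation}\label{eq:lwp}
\begin{aligned}
 \|\psi\|_{\mathcal S_\tau}&\lesssim\|\psi(0)\|_{H^s}+\|(i\partial_t+\Delta)\psi\|_{L^1H^s},\\
 \|F(\psi)-F(\psi')\|_{L^1H^s}&\lesssim\tau^{1-2\sigma/p}(R^2+R^{2\sigma})\|\psi-\psi'\|_{\mathcal S_\tau}
 \quad\text{if }\|\psi\|_{\mathcal S_\tau},\|\psi'\|_{\mathcal S_\tau}\le R.
\end{aligned}
\end{equation}
We use controls $h(t)=\tau^{-1}\chi^2e^{it\Delta}\phi$ with $\phi\in H^s$. They satisfy $\|h\|_{L^1H^s}\lesssim\|\phi\|_{H^s}$ uniformly in $\tau$. Duhamel's formula reads
\begin{equation}\label{eq:duh}
 e^{-i\tau\Delta}\psi(\tau)=\psi_0-i\Gamma_\tau\phi+\mathcal R(\phi),
\end{equation}
where
\[
 \Gamma_\tau=\frac1\tau\int_0^\tau e^{-it\Delta}\chi^2e^{it\Delta}\dd t,\qquad
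 \mathcal R(\phi)=-i\int_0^\tau e^{-it\Delta}F(\psi)\dd t .
\]

\begin{lemma}\label{lem:gram}
There is $c>0$, independent of $\tau\in(0,1]$, such that
\begin{equation}\label{eq:garding}
 \Real(\Gamma_\tau\phi,\phi)_{H^s}\ge c\|\phi\|_{H^s}^2-C(\tau)\|\phi\|_{H^{s-1/2}}^2 .
\end{equation}
Moreover, $\Gamma_\tau$ is invertible on $H^s$.
\end{lemma}
\begin{proof}
The argument follows \cite{BZ,BLR}. Apply \eqref{eq:planch} with $\nu=0$ and $\epsilon=\frac12$ to $\vartheta(2t/\tau-1)e^{it\Delta}\phi$. Squaring and dividing by $\tau$ gives \eqref{eq:garding} with $0$ in place of $s$. Now apply this to $\Lambda^s\phi$. The commutator $[\Lambda^s,\Gamma_\tau]$ maps $H^{s-1/2}$ to $H^{1/2}$, so \eqref{eq:garding} follows. Thus $\Gamma_\tau$ is a compact perturbation of a coercive operator, and it suffices to prove injectivity.

The kernel of $\Gamma_{\tau'}$ in $L^2$ consists of all $\phi$ with $\chi e^{it\Delta}\phi=0$ on $[0,\tau']$. It is finite-dimensional by the $L^2$ version of \eqref{eq:garding}, and it decreases with $\tau'$. It is therefore constant on some interval of values $\tau'<\tau$, and then invariant under $e^{it\Delta}$ for small $t>0$. If it were non-trivial, it would contain an eigenfunction vanishing on $\{\chi\ne0\}$. This contradicts elliptic unique continuation.
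\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Reaching a smooth state.}
Consider $\phi$ in the ball $\|\phi\|_{H^s}\le\frac2c(\|\psi_0\|_{H^s}+1)$. By \eqref{eq:lwp} we can fix $\tau\le T/8$ so small that on this ball the solution exists, $\|\mathcal R(\phi)\|_{H^s}\le1$, and $\mathcal R$ has Lipschitz constant at most $c/4$.

Let $\Pi$ be the spectral projector onto $\lambda_j>\lambda$. For large $\lambda$, \eqref{eq:garding} shows that $\Pi\Gamma_\tau\Pi$ has an inverse on $\Pi H^s$ of norm at most $2/c$. The map
\[
 \phi\longmapsto-i(\Pi\Gamma_\tau\Pi)^{-1}\Pi\big(\psi_0+\mathcal R(\phi)\big)
\]
is then a contraction of the above ball in $\Pi H^s$. For its fixed point, \eqref{eq:duh} gives $\Pi\psi(\tau)=0$. So $u=\psi(\tau)$ is smooth.

\textbf{Small states.}
Now take $\tau=\min\{1,T/8\}$. For data and $\phi$ of $H^s$-norm at most $\delta\ll1$, \eqref{eq:lwp} shows that $\mathcal R$ has size $O(\delta^3)$ and Lipschitz constant $O(\delta^2)$. So there are $\delta,\delta_0>0$ such that for data $\psi_*$ with $\|\psi_*\|_{H^s}\le\delta_0$ the map
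\[
 \phi\longmapsto-i\Gamma_\tau^{-1}\big(\psi_*+\mathcal R(\phi)\big)
\]
is a contraction of the ball of radius $\delta$. By \eqref{eq:duh}, its fixed point steers $\psi_*$ exactly to zero in time $\tau$.

\textbf{Concatenation.}
We steer $\psi_0$ to the smooth state $u$. By Theorem \ref{thm:core} (ii) we then reach the ball of radius $\delta_0$ in $H^s$ within a further time $T/8$, and from there we reach zero. With $h=0$ the solution stays at zero until time $T/2$.

The same construction steers $\overline{\psi_1}$ to zero in time $T/2$. As $P$ is real, (NLS) is invariant under $(\psi,h)(t)\mapsto(\bar\psi,\bar h)(T-t)$. This gives a solution on $[T/2,T]$ from zero to $\psi_1$. The combined control is piecewise continuous with values in $H^s$ and supported in $\omega$.
\end{proof}

\appendix

\section{Smoothing and proof of Lemma \ref{lem:smooth}}
We first show that, uniformly in $E\in\R$,
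\begin{equation}\label{eq:stat}
 \|u\|_{L^2}\lesssim\|(\Delta+E)u\|_{H^{\epsilon-1}}+\|\chi u\|_{L^2}+\|u\|_{H^{-1}} .
\end{equation}
If $E\le C_\epsilon^2$, then $|E-\lambda_j^2|\gtrsim1+\lambda_j^2$ outside a fixed finite set of indices, and \eqref{eq:stat} follows. If $E=\lambda^2>C_\epsilon^2$, let $\Pi$ project onto $\lambda/2\le\lambda_j\le2\lambda$. Then $\|(1-\Pi)u\|_{L^2}\lesssim\|(\Delta+E)u\|_{H^{-2}}$, and (H) gives
\[
 \|\Pi u\|_{L^2}\lesssim\|(\Delta+E)u\|_{H^{\epsilon-1}}+\|\chi u\|_{L^2}+\|(1-\Pi)u\|_{L^2}.
\]
This proves \eqref{eq:stat}. We apply it to $\Lambda^\nu u$ and use that $[\chi,\Lambda^\nu]$ has order $\nu-1$. Plancherel's theorem in time then gives \eqref{eq:planch}.

For smooth $u_0$ let $u(t)=e^{-tA}u_0$ if $t\ge0$ and $u(t)=e^{-|t|A^*}u_0$ if $t<0$. Then
\[
 (i\partial_t+\Delta)u=-i\operatorname{sgn}(t)\,\chi\Lambda\chi u,\qquad
 \frac{\mathrm d}{\mathrm dt}\|u\|_{L^2}^2=-2\operatorname{sgn}(t)\|\chi u\|_{H^{1/2}}^2 .
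\]
So $\|u_0\|_{L^2}$ controls $u$ in $L^\infty L^2$, $\chi u$ in $L^2H^{1/2}$, and $(i\partial_t+\Delta)u$ in $L^2H^{-1/2}$. We cut off in time and use \eqref{eq:planch} at regularity $\frac12-\epsilon$. This gives the case $\nu=0$ of
\begin{equation}\label{eq:L2smooth}
 \|e^{-tA}u_0\|_{L^2(0,1;H^{\nu+1/2-\epsilon})}\lesssim\|u_0\|_{H^\nu}.
\end{equation}
The general case follows from Duhamel's formula and Minkowski's inequality, because $\Lambda^\nu A\Lambda^{-\nu}-A$ is bounded on $L^2$. Since the semigroup is bounded on $H^{\nu+1/2-\epsilon}$ for $t\le1$,
\[
 t\,\|e^{-tA}u_0\|_{H^{\nu+1/2-\epsilon}}^2\lesssim\int_0^t\|e^{-t'A}u_0\|_{H^{\nu+1/2-\epsilon}}^2\dd t'\lesssim\|u_0\|_{H^\nu}^2 .
\]
Using this twice gives $\|e^{-tA}\|_{H^\nu\to H^{\nu+1-2\epsilon}}\lesssim t^{-1}$. By interpolation, the semigroup gains $\delta'(1-2\epsilon)$ derivatives at the cost $t^{-\delta'}$. For small $\epsilon$ this is \eqref{eq:parab}. \qed

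\section{Averaging and proof of Lemma \ref{lem:avg}}
Write $\cD f(t)=-i\int_0^te^{-(t-t')A}f(t')\dd t'$. We use the spaces
\[
\begin{array}{lll}
 \cY=L^{q/2}L^2,&\cY^+=L^qL^2&\text{if }d=2,\\[2pt]
 \cY=L^{q/2}L^2+L^1H^{4/5},\quad&\cY^+=L^qL^2+L^{24/23}H^{4/5}\quad&\text{if }d=3.
\end{array}
\]
A subscript $t$ denotes the norm over $[0,t]$.

\textbf{Linear estimates.}
We claim that
\begin{equation}\label{eq:lin}
 \|\cD f\|_{\cX_t}\lesssim\|f\|_{\cY_t}\ \text{ uniformly in }t\le1,\qquad
 \cD:L^{q/2}L^2\to\cX\ \text{ is compact}.
\end{equation}
Extending $f$ by zero, we may work on $[0,1]$. Put $r=\cD f$. By \eqref{eq:parab},
\begin{equation}\label{eq:gain}
 \|r\|_{L^\infty H^\nu}\lesssim\|f\|_{L^{q/2}L^2}\quad\Big(\nu<1-\frac2q\Big),\qquad
 \|r\|_{L^aH^\nu}\lesssim\|f\|_{L^1H^{4/5}}\quad\Big(\nu<\frac45+\frac1a\Big).
\end{equation}
For $d=2$ the first estimate gives the bound in \eqref{eq:lin}, with regularity to spare.

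Let $d=3$. The bound in $C([0,1];H^{4/5})$ follows from \eqref{eq:gain} and the boundedness of the semigroup. Let $S_\lambda$, with $\lambda\ge1$ dyadic, be smooth spectral Littlewood-Paley projectors. The semiclassical Strichartz estimate of \cite{BGT} states that
\[
 \|e^{it\Delta}S_\lambda u\|_{L^a(J;L^{a^*})}\lesssim\|S_\lambda u\|_{L^2},\qquad
 |J|=\lambda^{-1},\quad \frac2a+\frac3{a^*}=\frac32,\quad a\ge2 .
\]
As in \cite{ST,BGT}, we sum it over short intervals. Start Duhamel's formula at a point of $J$ where $\|S_\lambda r\|_{L^2}$ is minimal. Since $(i\partial_t+\Delta)r=f-i\chi\Lambda\chi r$, we get
\[
 \|S_\lambda r\|_{L^a(J;L^{a^*})}\lesssim\lambda^{\frac1a}\|S_\lambda r\|_{L^a(J;L^2)}
 +\lambda^{\frac1a-1}\|S_\lambda\chi\Lambda\chi r\|_{L^a(J;L^2)}+\|S_\lambda f\|_{L^1(J;L^2)} .
\]
Take the $\ell^a$-norm over a partition of $[0,1]$. The last term contributes at most $\lambda^{1/a-1}\|f\|_{L^aL^2}$, and also at most $\lambda^{-4/5}\|f\|_{L^1H^{4/5}}$, up to constants. With \eqref{eq:gain} we obtain
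\begin{equation}\label{eq:dyadic}
 \|S_\lambda r\|_{L^aL^2}+\lambda^{-1/a}\|S_\lambda r\|_{L^aL^{a^*}}\lesssim\lambda^{-\nu}\|f\|_{\cY}
 \qquad\text{for }(a,\nu)=\big(8,\tfrac9{10}\big),\ \big(\tfrac{12}5,\tfrac{99}{100}\big).
\end{equation}
For the first pair $a^*=\frac{12}5$, and we interpolate. For the second pair $a^*=\frac92$, and we use Bernstein's inequality. The results are
\[
 \lambda^{\frac45}\|S_\lambda r\|_{L^8L^{16/7}}\lesssim\lambda^{\frac3{32}-\frac1{10}}\|f\|_{\cY},\qquad
 \|S_\lambda r\|_{L^{12/5}L^{32}}\lesssim\lambda^{\frac{95}{96}-\frac{99}{100}}\|f\|_{\cY}.
\]
Both exponents are negative, so we can sum over $\lambda$.

In both dimensions we have shown that $S_\lambda\cD:L^{q/2}L^2\to\cX$ has norm $O(\lambda^{-\delta})$ for some $\delta>0$. Each $S_\lambda\cD$ is compact by the Arzel\`a-Ascoli theorem, since $\partial_tr$ is bounded in $L^{q/2}H^{-2}$. This proves \eqref{eq:lin}.

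\textbf{Nonlinear estimates.}
Suppose that the $L^q$-norms of the coefficients of an admissible $G$ and the $\cX$-norms of $r,r'$ are at most $R$. Then
\begin{equation}\label{eq:nonlin}
 \|G(r)-G(r')\|_{\cY^+_t}\le C(R)\|r-r'\|_{\cX_t}.
\end{equation}
For $d=2$ this is H\"older's inequality and $\cX\subset L^\infty L^{8\sigma+4}$. For $d=3$ the terms of degree at most two lie in $L^qL^2$, because $\cX\subset L^\infty L^{30/7}$ and $q\ge30$. The cubic term has a constant coefficient. By the fractional Leibniz rule,
\begin{equation}\label{eq:cubic}
 \|r_1r_2r_3\|_{L^{24/23}H^{4/5}}\lesssim\sum_{j}\|r_j\|_{L^8W^{4/5,16/7}}\prod_{l\ne j}\|r_l\|_{L^{12/5}L^{32}} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:avg} (i)]
We look for $r_N=v+z$ with
\[
 z=\cD\big[G_N(v+z)-G_N(v)\big]+y_N,\qquad y_N=\cD\big[G_N(v)-G(v)\big].
\]
The terms of top degree cancel in $G_N(v)-G(v)$, so this difference tends weakly to zero in $L^{q/2}L^2$. By compactness, $y_N\to0$ in $\cX$.

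For $\kappa\ge1$ use the equivalent norm $\|z\|_\kappa=\sup_{t\le\tau}e^{-\kappa t}\|z\|_{\cX_t}$. Cutting $[0,t]$ at the points $t-j/\kappa$ and using H\"older's inequality in time gives
\[
 \|f\|_{\cY_t}\le\kappa^{-1/q}\sum_{0\le j<\kappa t}\|f\|_{\cY^+_{t-j/\kappa}}.
\]
With \eqref{eq:lin} and \eqref{eq:nonlin} it follows that, on bounded subsets of $\cX$ and uniformly in $N$,
\begin{equation}\label{eq:contr}
 \big\|\cD[G_N(r)-G_N(r')]\big\|_\kappa\le C\kappa^{-1/q}\|r-r'\|_\kappa .
\end{equation}
Fix $\kappa$ so that the constant is at most $\frac12$ on the unit ball of $\cX$ around $v$. The set $\{\|z\|_\kappa\le e^{-\kappa}\}$ lies in the unit ball of $\cX$. For large $N$ the contraction principle gives a solution in this set, with $\|z\|_\kappa\le2\|y_N\|_\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:avg} (ii)]
For smooth coefficients we claim that
\begin{equation}\label{eq:Linfty}
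 \|\cD G(r)\|_{L^{2\sigma}L^\infty}\le C(G,\|r\|_{\cX}).
\end{equation}
If $d=2$, a product of at most $2\sigma+1$ functions in $H^{1-1/(4\sigma+2)}$ lies in $H^{1/2}$. So $\cD G(r)\in L^\infty H^{5/4}$ by \eqref{eq:parab}. If $d=3$, then $G(r)\in L^1H^{4/5}$ by \eqref{eq:cubic}. For such a forcing the proof of \eqref{eq:dyadic} also applies with $(a,\nu)=(2,\frac54)$. Bernstein's inequality then gives $\|S_\lambda\cD G(r)\|_{L^2L^\infty}\lesssim\lambda^{-1/4}$. This proves \eqref{eq:Linfty}.

We also have the tame estimate
\begin{equation}\label{eq:tame}
 \|G(r)\|_{H^\nu}\lesssim(1+\|r\|_{L^\infty}^{2\sigma})(1+\|r\|_{H^\nu}),\qquad\nu\ge0 .
\end{equation}
By \eqref{eq:contr}, solutions in $\cX$ are unique, so $r$ agrees with the maximal smooth solution as long as that exists. By \eqref{eq:Linfty}, \eqref{eq:tame} and Gr\"onwall's inequality, no Sobolev norm of the latter blows up on $[0,\tau]$. Hence $r$ is smooth.

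Now let $G=F$ on $[t_0,\tau]$ and $t_1=(t_0+\tau)/2$. All bounds below depend only on the stated quantities. Start Duhamel's formula at $t_0$. Repeated use of \eqref{eq:parab} bounds $e^{-(t-t_0)A}r(t_0)$ in $H^2$ for $t\ge t_1$. With \eqref{eq:Linfty} this bounds $r$ in $L^{2\sigma}(t_1,\tau;L^\infty)$.

Suppose $r(t')$ is bounded in $H^\nu$ for some $t'\in[t_1,\tau)$, as is the case for $\nu=0$ and $t'=t_1$. By \eqref{eq:tame} and Gr\"onwall's inequality, $r$ is bounded in $L^\infty H^\nu$ and $F(r)$ in $L^1H^\nu$ on $[t',\tau]$. By \eqref{eq:L2smooth}, $r$ is bounded in $L^2H^{\nu+1/4}$ there. So $r(t'')$ is bounded in $H^{\nu+1/4}$ for some $t''\in[t',(t'+\tau)/2]$. Iterating proves the claim.
\end{proof}

\section{The X-ray transform and proof of Lemma \ref{lem:xray}}
We use the following standard fact \cite{FSU}. There is $\delta>0$ such that, if $m$ is supported in $|t|<2\delta$, then $\cN_m$ is a pseudodifferential operator of order $-1$. Its operator norms are bounded by finitely many derivatives of $m$. We also use that the measure $\mathrm d\zeta=\mathrm d\xi\dd x$ is invariant under $\Phi_t$.

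Suppose first that $m$ is supported in $|t-t_0|<\delta$. A change of variables along the flow gives
\[
 \|R_mu\|_{L^2(SM)}^2=(\cN_{\tilde m}u,u)_{L^2},\qquad
 \tilde m(t,\zeta)=\int m(t+t',\Phi_{-t'}\zeta)\,\overline{m(t',\Phi_{-t'}\zeta)}\dd t' .
\]
The weight $\tilde m$ is supported in $|t|<2\delta$. By a partition of unity in $t$, it follows for every $m$ that
\begin{equation}\label{eq:half}
 \|R_mu\|_{L^2(SM)}\lesssim\|m\|_{C^l}\|u\|_{H^{-1/2}},
\end{equation}
with a fixed $l$ and a constant depending on the support of $m$.

Take $\phi\in C_c^\infty((-1,1))$ with integral one. By flow invariance,
\[
 (\cN_mu,u')_{L^2}=\iiint\phi(t')\,m(t-t',\Phi_{t'}\zeta)\,u(\gamma_\zeta(t))\,\overline{u'(\gamma_\zeta(t'))}\dd t\dd t'\dd\zeta .
\]
Let $\tilde\phi\in C_c^\infty((-\pi,\pi))$ equal one on $[-1,1]$. A Fourier series in $t'$ writes the weight as $\sum_{j\in\mathbb Z}m_j(t,\zeta)\,\tilde\phi(t')e^{ijt'}$. The $m_j$ have a common compact support and decay rapidly in $C^l$. The Cauchy-Schwarz inequality and \eqref{eq:half}, applied to each term, show that $\cN_m:H^{-1/2}\to H^{1/2}$ is bounded.

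Let $Y_1,\dots,Y_n$ be smooth vector fields spanning every tangent space. By the chain rule,
\[
 Y_i\cN_m=\cN_{m_{i0}}+\sum_{j=1}^n\cN_{m_{ij}}Y_j
\]
with weights $m_{ij}\in C_c^\infty(\R\times SM)$. By induction, $\cN_m:H^{j-1/2}\to H^{j+1/2}$ is bounded for all integers $j\ge0$. The adjoint of $\cN_m$ is the operator of the same type with weight $\overline{m(-t,\Phi_t\zeta)}$. Duality and interpolation give all real exponents. \qed

\end{document}
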